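\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\lam}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
\title[Eigenfunctions on manifolds with rough boundary]{Uniform bounds for eigenfunctions of the Laplacian on manifolds with rough boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact $n$-manifold with smooth boundary, normalized eigenfunctions with eigenvalue $-\lam^2$, and more generally spectral clusters of unit width, are $O(\lam^{(n-1)/2})$. We ask how smooth the boundary has to be. For the Dirichlet problem a Lipschitz boundary suffices and a H\"older boundary does not. For the Neumann problem on surfaces, the cluster bound holds for $C^{1,\alpha}$ boundaries if $\alpha>2/3$ and may fail if $\alpha<2/3$. In higher dimensions the critical exponent lies between $2/3$ and $1/\sqrt2$. On a $C^1$ domain, single Neumann eigenfunctions can be as large as $\lam^{n/2-o(1)}$.
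\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a relatively compact open subset of a smooth manifold of dimension $n\geq2$, with a Riemannian metric $g$ whose coefficients are Lipschitz. We say that $\partial M$ is Lipschitz, $C^{1,\alpha}$, etc., if near each boundary point there are smooth coordinates in which $M=\{x_n>\gamma(x')\}$ with $\gamma$ in that class. Let $u_1,u_2,\ldots$ be a real orthonormal basis of $L^2(M)$ consisting of weak solutions of
$$
(\Delta+\lam_j^2)u_j=0,\qquad u_j|_{\partial M}=0\quad\text{or}\quad\partial_\nu u_j|_{\partial M}=0,
$$
and put $u_I(x)=(\sum_{\lam_j\in I}u_j(x)^2)^{1/2}$. For smooth $g$ and $\partial M$, Grieser \cite{Gr} proved the bound $\|u_j\|_\infty\leq C\lam_j^{(n-1)/2}$, which is attained on the ball. In that setting the stronger estimate
\begin{equation}\label{main}
\sup_{x\in M}u_{[\lam-1,\lam]}(x)\leq C\lam^{(n-1)/2},\qquad\lam\geq1,
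\end{equation}
is also known. We study how much regularity of the boundary these bounds require. The answer depends on the boundary condition.

\begin{theorem}\label{thmpos}
The estimate \eqref{main}, and hence $\|u_j\|_\infty\leq C\lam_j^{(n-1)/2}$ for $\lam_j\geq1$, holds in each of the following cases:
\begin{enumerate}
\item[(a)] Dirichlet condition, $\partial M$ Lipschitz;
\item[(b)] Neumann condition, $\partial M\in C^{1,\alpha}$ with $\alpha\geq1/\sqrt2$;
\item[(c)] Neumann condition, $n=2$, $g$ smooth, $\partial M\in C^{1,\alpha}$ with $\alpha>2/3$.
\end{enumerate}
\end{theorem}

Integrating the square of \eqref{main} gives:

\begin{cor}
In these cases $[\lam-1,\lam]$ contains at most $C\lam^{n-1}$ of the $\lam_j$, counted with multiplicity.
\end{cor}

The hypotheses can hardly be weakened, even for the Euclidean metric.

\begin{theorem}\label{thmneg}
For every $n\geq2$ there are bounded domains in $\R^n$ of the following kinds:
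\begin{enumerate}
\item[(a)] for each $\alpha<1$, a $C^{0,\alpha}$ domain on which \eqref{main} fails for the Dirichlet problem;
\item[(b)] for each $\alpha<2/3$, a $C^{1,\alpha}$ domain on which \eqref{main} fails for the Neumann problem;
\item[(c)] a $C^1$ domain with a sequence of Neumann eigenfunctions such that $\|u_j\|_\infty\geq\lam_j^{n/2-o(1)}$.
\end{enumerate}
\end{theorem}

Thus Grieser's theorem extends to all Lipschitz domains for the Dirichlet problem. For the Neumann problem on such domains, the exponent in the elementary bound $C\lam^{n/2}$ cannot be lowered at all. The critical class for \eqref{main} is $C^{0,1}$ for the Dirichlet problem, and $C^{1,2/3}$ for the Neumann problem on surfaces. We do not decide the endpoint $\alpha=2/3$, nor the range $2/3<\alpha<1/\sqrt2=0.707\ldots$ when $n\geq3$. Note also that parts (a) and (b) of Theorem \ref{thmneg} concern $u_{[\lam-1,\lam]}$, not single eigenfunctions.
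\medskip

{\em Outline of the proofs.}
Estimate \eqref{main} amounts to saying that a ball of radius $1/\lam$ carries mass $O(1/\lam)$. We prove this by differentiating the energy along a radial vector field. In the Dirichlet case, adding a large constant inward field gives the boundary term the right sign, and nothing else is needed.

In the Neumann case the boundary term contains $\lam^2u^2-|\nabla u|^2$ and has no sign, so the field must be made tangent to $\partial M$. We do this by parallel transport through the mollifications of the boundary. The resulting error is essentially $\lam^{-\alpha}\int_{\partial M}u^2$. On the disk $\int_{\partial M}u^2$ can be of order $\lam^{2/3}$, and this is the origin of the exponent $2/3$. A linear argument bounds the boundary integral by $\lam^{(1+\alpha)/(1+2\alpha)}$, which gives (b). On surfaces we reach $\lam^{2/3}$, up to a logarithm, by an argument which is quartic in $u$: the determinant of the stress tensor controls the gradient of the energy density, and is itself controlled by a div-curl estimate.

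This error term reflects a real effect. Ripples with period half a wavelength and slope about $\lam^{-2/3}$ turn a whispering gallery wave around, and for $\alpha<2/3$ they fit into a $C^{1,\alpha}$ boundary. To prove Theorem \ref{thmneg}(b) we trap a wave with such ripples and focus it with a chain of small mirrors.
\medskip

{\em Related results.}
For closed manifolds \eqref{main} is classical, see \cite{Ho}. For smooth boundaries see Sogge \cite{So}, Xu \cite{Xu} and the discussion of Ivrii's work in \cite{Gr}; $L^p$ bounds are in \cite{SS}. Smith \cite{Sm} proved \eqref{main} for Lipschitz metrics on closed manifolds, and it fails for H\"older metrics \cite{KST}. Smith's theorem applies to manifolds with boundary by doubling, but flattening the boundary keeps the metric Lipschitz only down to the class $C^{1,1}$. Planar polygons were treated by Blair, Ford and Marzuola \cite{BFM}. Christianson and Toth proved mass bounds in small balls by stationary methods, for smooth boundaries \cite{CT1} and, at radii $\lam^{-\delta}$ with $\delta<1$, for piecewise smooth planar domains \cite{CT2}. In \cite{CT1} they deduce Grieser's theorem from such bounds, following an observation of Sogge, and we use the same reduction. We know of no earlier proof of \eqref{main} for general Lipschitz boundaries, or for general $C^{1,\alpha}$ boundaries with some $\alpha<1$.

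Several tools are borrowed. The multipliers go back to Rellich and Morawetz, their use with Morrey norms to Perthame and Vega \cite{PeV}, and the vertical field on a graph domain is familiar from scattering theory \cite{CM}. For smooth boundaries the bound $\int_{\partial M}u^2\leq C\lam^{2/3}$ is due to Tataru \cite{Ta}. Our quartic argument is a stationary relative of the bilinear virial identities of Planchon and Vega \cite{PlV} and of Serre's estimates for determinants of divergence-free tensors \cite{Se}. Waves guided by periodic gratings are classical, see \cite{BS}, and localization by resonant oscillations of the coefficients is used in \cite{CZ,KST}.
\medskip

{\em Contents of the paper.}
Section \ref{secbasic} relates \eqref{main} to mass bounds, proves Theorem \ref{thmneg}(a), and derives the inequality on which the upper bounds rest. Theorem \ref{thmpos}(a) is proved in Section \ref{secball}, part (b) in Sections \ref{seclayer} and \ref{secneu}, and part (c) in Section \ref{secsurf}. The two Neumann counterexamples are in Section \ref{secex}.

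\section{Basic facts about $u_{[\lam-1,\lam]}$}\label{secbasic}

\subsection{Notation}
A {\em cluster} is a real combination $u$ of the $u_j$ with $\lam_j\in[\lam-1,\lam]$ and $\|u\|_2\leq1$. The left side of \eqref{main} is the largest value of $\|u\|_\infty$ over all clusters. Constants $C,c>0$ are independent of $u$ and $\lam$, and $A\approx B$ means $cB\leq A\leq CB$.

Around any point of $\overline M$ we use coordinates centered at that point and defined on $B_4$, where $B_r=\{|x|<r\}$. In them $M$ coincides with $\Omega=\{x_n>\gamma(x')\}$ or with $\Omega=\R^n$, and a cluster satisfies
\begin{equation}\label{eq}
\dv(a\nabla u)+\lam^2\rho u=f
\end{equation}
weakly, with its boundary condition. Here $a=(a^{ij})$ and $\rho$ are Lipschitz and uniformly positive. By a linear change of coordinates we arrange $a(0)=I$. All bounds on $a,\rho,\gamma$ are uniform in the center. Integrals are taken over the part of the indicated set in $\Omega$, and over $\Omega\cap B_2$ if no set or cutoff is indicated. Put
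$$
E=|\nabla u|^2+\lam^2\rho u^2,\qquad\LL=a\nabla u\cdot\nabla u-\lam^2\rho u^2,\qquad\EE=\int_{B_4}(E+f^2).
$$
For a cluster, $\EE\leq C\lam^2$. By $\chi$ we denote smooth cutoff functions with values in $[0,1]$, equal to $1$ on the ball on which an estimate is wanted. The outer unit normal is $\nu$.

\subsection{Mass in small balls}

\begin{lemma}\label{lmass}
Let $\partial M$ be Lipschitz. Then clusters satisfy $\|u\|_\infty\leq C\lam^{n/2}$. If all clusters satisfy $\int_{B(x,1/\lam)}u^2\leq C/\lam$ for all $x$, then \eqref{main} holds.
\end{lemma}

\begin{proof}
Flatten the boundary by a bi-Lipschitz map and reflect $u$ oddly or evenly. The local boundedness theorem for equations with bounded measurable coefficients (\cite{GT}, Theorem 8.17), at scale $1/\lam$, gives
\begin{equation}\label{moser}
|u(x)|\leq C\lam^{n/2}\|u\|_{L^2(B(x,1/\lam))}+C\lam^{-2}\|f\|_\infty.
\end{equation}
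In particular eigenfunctions are bounded, so the left side $U$ of \eqref{main} is finite and we may assume that $\lam$ is large. Since $(\Delta+\lam^2)u/2\lam$ is again a cluster, $\|f\|_\infty\leq C\lam U$. Take the supremum over $x$ and $u$ in \eqref{moser}, and absorb the last term.
\end{proof}

For the counterexamples we need a converse. Let $M\subset\R^n$ be bounded, with discrete spectrum, and put $\|\phi\|_{1,\lam}^2=\|\nabla\phi\|_2^2+\lam^2\|\phi\|_2^2$. For $v$ in the form domain ($H_0^1$ or $H^1$), define the {\em defect}
$$
d_\lam(v)=\sup_{\|\phi\|_{1,\lam}=1}\Big|\int_M\nabla v\cdot\nabla\phi-\lam^2v\phi\Big|,
$$
where $\phi$ runs through the form domain. By Green's formula and the trace inequality,
\begin{equation}\label{defect}
d_\lam(v)\leq\lam^{-1}\|(\Delta+\lam^2)v\|_2+C\lam^{-1/2}\|\partial_\nu v\|_{L^2(\partial M)}
\end{equation}
for smooth $v$ and Lipschitz $\partial M$. In the Dirichlet case the last term is absent and no regularity of $\partial M$ is needed. A jump of the normal derivative across an interior hypersurface contributes in the same way as the boundary term. Up to a constant factor, $d_\lam(v)$ depends only on the shape of $M$ within distance $1/\lam$ of the support of $v$, since $\phi$ may be cut off there.

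\begin{lemma}\label{lconv}
If \eqref{main} holds, then for all such $v$, all $\lam\geq1$ and all balls $B$ of radius $1/\lam$,
\begin{equation}\label{conv}
\lam\|v\|_{L^2(B)}^2\leq C\|v\|_2\big(\|v\|_2+d_\lam(v)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $v=\sum c_ju_j$, $\|v\|_2=1$ and $d=d_\lam(v)$. Then
$$
d^2=\sum c_j^2\frac{(\lam_j^2-\lam^2)^2}{\lam_j^2+\lam^2}\geq\sum c_j^2(\lam_j-\lam)^2.
$$
The part of $v$ with $\lam_j>2\lam$ has squared norm at most $\min(1,d^2/\lam^2)\leq d/\lam$. Split the rest into pieces $v_m$ with frequencies in $[m-1,m]$. Cauchy--Schwarz with the weight $1+(m-\lam)^2/(1+d)^2$ gives $\sum\|v_m\|_2\leq C(1+d)^{1/2}$, and \eqref{main} gives $\|v_m\|_{L^2(B)}\leq C\lam^{-1/2}\|v_m\|_2$.
\end{proof}

\subsection{The cusp}
We prove Theorem \ref{thmneg}(a). Let $M$ equal $\{x_n>|x'|^\alpha\}$ near $0$ and be smooth elsewhere. Let $\varphi$ be the first Dirichlet eigenfunction of the unit ball of $\R^{n-1}$, with eigenvalue $-\mu^2$. For small $t>0$ put
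$$
\lam=\mu t^{-1/\alpha},\qquad\ell=(t/\lam^2)^{1/3},\qquad v=\varphi(x'/x_n^{1/\alpha})\,\chi((x_n-t)/\ell).
$$
As $t\to0$ we have $\lam t\to\infty$, hence $\lam\ell\to\infty$ and $\ell/t\to0$. Furthermore
$$
\|(\Delta+\lam^2)v\|_2\leq C(\lam^2\ell/t+\ell^{-2})\|v\|_2\leq C\ell^{-2}\|v\|_2,
$$
and the ball of radius $1/\lam$ about $(0,t)$ carries a fraction at least $c/\lam\ell$ of the mass of $v$. So \eqref{conv} would give $1\leq C(\ell+1/\lam\ell)$, which is false for small $t$.

\subsection{A Rellich inequality}
We use a one-sided variation, which requires no boundary values of $\nabla u$. For a vector field $X$ write $DX[u]=\sum a^{ij}\,\partial_ju\,\partial_iX^k\,\partial_ku$.

\begin{lemma}\label{lrellich}
Let $u$ solve \eqref{eq}. Let $X$ and $q$ be a Lipschitz vector field and a Lipschitz function with $|X|\leq C$, $|q|\leq C\lam$. In the Dirichlet case assume $X_n\geq\operatorname{Lip}(\gamma)|X'|$ everywhere. In the Neumann case assume $\gamma\in C^1$ and $X\cdot\nu\geq0$ on $\partial\Omega$. Then
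\begin{multline}\label{rellich}
2\int\chi\,DX[u]\leq\int\chi\big((\dv X-q)\LL-u\,a\nabla u\cdot\nabla q\big)\\
+\lam^2\int_{\partial\Omega}\chi\rho u^2X\cdot\nu+C\EE,
\end{multline}
where $C$ does not depend on the derivatives of $X$ and $q$.
\end{lemma}

\begin{proof}
In the Neumann case we may assume $X\cdot\nu>0$, by subtracting $\eps\be_n$ from $X$ and letting $\eps\to0$ at the end. Let $Y=\chi X$ and $\Phi_t=\mathrm{id}-tY$. For small $t>0$ this is a bi-Lipschitz map which sends the complement of $\Omega$ into itself (Dirichlet), or $\Omega$ into itself (Neumann). Hence $v_t=u\circ\Phi_t$, with $u$ extended by zero in the Dirichlet case, differs from $u$ by an admissible test function.

Let $Q(v)=\int_{B_4}a\nabla v\cdot\nabla v$. Change variables in $Q(v_t)$, and in the Neumann case enlarge $\Phi_t(\Omega)$ to $\Omega$. Since $a$ is Lipschitz, this gives
$$
\limsup_{t\to0+}\frac{Q(v_t)-Q(u)}t\leq\int_{B_4}\big(\dv Y\,a\nabla u\cdot\nabla u-2DY[u]\big)+C\EE.
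$$
On the other hand, by convexity of $Q$ and \eqref{eq},
$$
\frac{Q(v_t)-Q(u)}t\geq2\int_{B_4}(\lam^2\rho u-f)\frac{v_t-u}t\longrightarrow-2\int_{B_4}(\lam^2\rho u-f)\,Y\cdot\nabla u.
$$
Integrate $\rho Y\cdot\nabla(u^2)$ by parts. The terms containing $f$, $\nabla\rho$ or $\nabla\chi$ are $O(\EE)$, and we obtain \eqref{rellich} with $q=0$. Finally, testing \eqref{eq} with $\chi qu$ gives $\int\chi q\LL=-\int\chi u\,a\nabla u\cdot\nabla q+O(\EE)$.
\end{proof}

\section{Estimates in small balls}\label{secball}

Let $\psi=(r^2+|x|^2)^{1/2}$. Then $|\nabla\psi|\leq1$, $|\nabla^j\psi|\leq C\psi^{1-j}$ and $\nabla^2\psi\geq r^2\psi^{-3}I$. In this section $\chi=1$ on $B_1$ and $\chi=0$ outside $B_2$.

\begin{lemma}\label{labsorb}
Let $u$ solve \eqref{eq} with either boundary condition. Let $\lam\geq1$, $0<\alpha\leq1$ and $A\geq\EE$. Suppose that for all $r\in[1/\lam,1]$
\begin{equation}\label{hyp}
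\int\chi\,\nabla^2\psi(\nabla u,\nabla u)\leq CA+C\int(\psi^{\alpha-1}+\lam^{-1}\psi^{-2})E.
\end{equation}
Then $\int_{B_r}E\leq CAr$ for these $r$.
\end{lemma}

\begin{proof}
Let $K$ be a large and $\delta$ a small constant. We may assume $\lam\geq2K$. Put $m=\sup R^{-1}\int_{B_R}E$, the supremum over $K/\lam\leq R\leq2$, and let $K/\lam\leq r\leq1$. Decomposing dyadically in $\psi$ we find
$$
\int\lam^{-1}\psi^{-2}E\leq Cm/K,\qquad\int\psi^{\alpha-1}E\leq C\delta^\alpha m+\delta^{\alpha-1}\EE.
$$
The left side of \eqref{hyp} is at least $cr^{-1}\int_{B_r}|\nabla u|^2$. Testing \eqref{eq} with $\chi(2x/r)^2u$ gives
$$
\lam^2\int_{B_{r/2}}u^2\leq C\int_{B_r}\big(|\nabla u|^2+r^{-2}u^2+|fu|\big)\leq C\int_{B_r}|\nabla u|^2+Cr(m/K^2+\EE).
$$
Since radii $R\geq1/2$ contribute at most $2\EE$ to $m$, we obtain $m\leq C_\delta A+C(\delta^\alpha+1/K)m$. Thus $m\leq CA$. Radii between $1/\lam$ and $K/\lam$ cost only a factor $K$.
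\end{proof}

\begin{proposition}\label{pdir}
Let $u$ solve \eqref{eq}, where either $\Omega=\R^n$, or $\gamma$ is Lipschitz and $u$ vanishes on $\partial\Omega$. Then $\int_{B_r}E\leq Cr\EE$ for $1/\lam\leq r\leq1$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lrellich} with $X=\nabla\psi+(1+\operatorname{Lip}\gamma)\be_n$ and $q=\Delta\psi=\dv X$, the Euclidean Laplacian. (If $\Omega=\R^n$, take $X=\nabla\psi$.) Since $|a-I|\leq C|x|$, we have $DX[u]=\nabla^2\psi(\nabla u,\nabla u)+O(E)$. Also $|u\,a\nabla u\cdot\nabla q|\leq C\lam^{-1}\psi^{-2}E$. So \eqref{hyp} holds with $A=\EE$.
\end{proof}

With Lemma \ref{lmass} this proves Theorem \ref{thmpos}(a).

\section{Estimates in the boundary layer}\label{seclayer}

In Sections \ref{seclayer}--\ref{secsurf}, $u$ is a Neumann cluster, $\lam$ is large, and $\partial M\in C^{1,\alpha}$ with $2/3<\alpha<1$. We measure concentration at the boundary by
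$$
\Theta=\sup_{\sigma\geq1/\lam}\ \frac1\sigma\int_{\dist(x,\partial M)<\sigma}\big(u^2+\lam^{-2}|\nabla u|_g^2\big),\qquad N=1+\lam^{-\alpha}\Theta.
$$
The trace inequality in the layer of width $1/\lam$ gives $\int_{\partial M}u^2\leq C\Theta$.

In a boundary chart let $y=x_n-\gamma(x')$. Let $\gamma_s$ be the mollification of $\gamma$ at scale $s$ and $\theta_s=(-\nabla\gamma_s,1)$. Then $\theta_0=\nabla y$ and
\begin{equation}\label{theta}
|\theta_s-\theta_0|\leq Cs^\alpha,\qquad|\nabla_{x',s}^j\theta_s|\leq Cs^{\alpha-j}\quad(j=1,2).
\end{equation}
The function $w=a\theta_0\cdot\nabla u$ serves as normal derivative. Put
$$
\beta=\frac\alpha{1+\alpha},\qquad\sigma_0=\lam^{-1/(1+\beta)}=\lam^{-(1+\alpha)/(1+2\alpha)}.
$$

\begin{lemma}\label{llayer}
We have $\int_{B_2\cap\{y<\sigma\}}w^2\leq C\lam^2\sigma^{2\beta}$ for $\sigma\geq\sigma_0$, and $\Theta\leq C/\sigma_0$.
\end{lemma}

\begin{proof}
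We may assume $\sigma\leq1$. Let $\ell=\sigma^{1/(1+\alpha)}$, so that $\ell^\alpha=\sigma^\beta$ and $\ell^{\alpha-1}=\sigma^{2\beta-1}$. We use Lemma \ref{lrellich} with
$$
h=e^{-y/\sigma},\qquad X=(1-h)\,a\theta_\ell,\qquad q=\sigma^{-1}h\,\theta_{1/\lam}\cdot a\theta_\ell.
$$
The field $X$ vanishes on the boundary. By \eqref{theta}, $a\theta_\ell\cdot\nabla u=w+O(\sigma^\beta|\nabla u|)$ and
\begin{align*}
DX[u]&\geq\tfrac12\sigma^{-1}hw^2-C\sigma^{2\beta-1}E,\\
|\dv X-q|&\leq C\sigma^{-1}(\sigma^{2\beta}+\lam^{-\alpha}),\\
|u\,a\nabla u\cdot\nabla q|&\leq C\sigma^{-2}h|uw|+C\sigma^{-1}\lam^{-\alpha}E.
\end{align*}
Hence, by Cauchy--Schwarz,
\begin{equation}\label{hw}
\int\chi hw^2\leq C(\lam^2\sigma^{2\beta}+\lam^{2-\alpha}+\sigma^{-2})\leq C\lam^2\sigma^{2\beta}.
\end{equation}
In the last step we used $\sigma\geq\sigma_0$ and $\sigma_0^{2\beta}=\lam^{-2\alpha/(1+2\alpha)}\geq\lam^{-\alpha}$.

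Now take $\sigma=\sigma_0$ and $0<\tau\leq\sigma_0$. The divergence of $\chi\min(y/\tau,1)\,hu^2a\theta_\ell$ has integral zero, and $\theta_0\cdot a\theta_\ell\geq c$. With \eqref{hw} this gives
$$
\frac1\tau\int_{y<\tau}\chi u^2\leq\frac C{\sigma_0}+C\int\chi h|u|\,|a\theta_\ell\cdot\nabla u|\leq\frac C{\sigma_0}+C\lam\sigma_0^\beta\leq\frac C{\sigma_0}.
$$
For $\tau\geq\sigma_0$ the same bound is trivial. For $\tau\geq1/\lam$, testing \eqref{eq} with $u$ times the square of a cutoff gives
$$
\int_{B_2\cap\{y<\tau\}}|\nabla u|^2\leq C\lam^2\int_{B_3\cap\{y<2\tau\}}u^2+C\lam\leq C\lam^2\tau/\sigma_0.
$$
Summing over finitely many charts gives the bound for $\Theta$.
\end{proof}

\begin{lemma}\label{lerr}
With $s=y+1/\lam$,
$$
\int\big(s^{\alpha-1}|w|\,|\nabla u|+\lam^{-1}s^{\alpha-2}E\big)\leq C\lam^2N.
$$
\end{lemma}

\begin{proof}
Consider the region $s\approx\sigma$, with $\sigma\geq1/\lam$ dyadic. The second term contributes at most $C\lam\sigma^{\alpha-1}\Theta$, and these bounds sum to $C\lam^{2-\alpha}\Theta$. By Lemma \ref{llayer}, the first term contributes at most $C\lam^2\sigma^{\alpha+\beta-1}$ if $\sigma\geq\sigma_0$, and at most $C\lam^2\sigma^{\alpha-1}\sigma_0^\beta(\sigma/\sigma_0)^{1/2}$ if $\sigma\leq\sigma_0$. Since $\alpha>1/2$ and $\alpha+\beta>1$, these sum to $O(\lam^2)$.
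\end{proof}

\section{The Neumann problem}\label{secneu}

\begin{proposition}\label{pneu}
For all $x\in\overline M$ and $r\geq1/\lam$,
$$
\int_{B(x,r)}\big(|\nabla u|_g^2+\lam^2u^2\big)\leq C\lam^2Nr.
$$
\end{proposition}

If $\alpha\geq1/\sqrt2$, then $(1+\alpha)/(1+2\alpha)\leq\alpha$, so $N\leq C$ by Lemma \ref{llayer}. Theorem \ref{thmpos}(b) therefore follows from the proposition and Lemma \ref{lmass}.

Center the coordinates at a boundary point, with $a(0)=I$, $\gamma(0)=0$ and $\nabla\gamma(0)=0$. Let $\zeta_s(x')=a\theta_s/(\theta_s\cdot a\theta_s)$, where $a$ is evaluated at $(x',\gamma(x'))$. Then $\theta_s\cdot\zeta_s=1$ and $|\nabla_{x',s}\zeta_s|\leq Cs^{\alpha-1}$ for bounded $s$. We need a frame adapted to the boundary whose large derivatives all point in the direction $\zeta_s$.

\begin{lemma}\label{lframe}
There are matrices $R=R_s(x')$ such that, for bounded $x'$ and $s>0$,
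$$
\theta_s^TR=\be_n^T,\qquad|R-I|\leq C(s+|x'|)^\alpha,\qquad\partial R=-\zeta_s(\partial\theta_s)^TR+O(1),
$$
where $\partial$ is any first derivative in $(x',s)$.
\end{lemma}

\begin{proof}
Let $P_0=\zeta_s(\partial_s\theta_s)^T$ and $P_k=\zeta_s(\partial_k\theta_s)^T$ for $1\leq k<n$. Solve $\partial_sR=-P_0R$ with $R_1=I+\be_n(\nabla\gamma_1,0)^T$. Then $\theta_s^TR$ is independent of $s$ and equals $\be_n^T$. Since $|P_0|\leq Cs^{\alpha-1}$, both $R$ and $R^{-1}$ are bounded and have limits as $s\to0$. The matrix $W=\partial_kR+P_kR$ satisfies
$$
\partial_sW=-P_0W+\big(\partial_sP_k-\partial_kP_0+[P_0,P_k]\big)R.
$$
The second derivatives of $\theta_s$ cancel in the bracket, which is therefore $O(s^{2\alpha-2})$. This is integrable because $\alpha>1/2$, so $W$ is bounded.

Now multiply $R$ on the right by $R_0(0)^{-1}$. Since $\theta_0(0)=\be_n$, the first and third properties are preserved, and now $R_0(0)=I$. The second property follows by integrating $|\partial R|\leq Cs^{\alpha-1}$ along the polygon with vertices $(0,0)$, $(0,s+|x'|)$, $(x',s+|x'|)$, $(x',s)$.
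\end{proof}

\begin{proof}[Proof of Proposition \ref{pneu}]
First let the center be a boundary point as above, and let $1/\lam\leq r\leq1$. Put $s=y+1/\lam$, so that $s\leq C\psi$, and
$$
V(x)=(\nabla\psi)(x',y),\qquad X=R_s(x')V-C_0\lam^{-\alpha}\be_n.
$$
On the boundary $\theta_{1/\lam}\cdot RV=V_n=0$. By \eqref{theta}, $0\leq X\cdot\nu\leq C\lam^{-\alpha}$ there if $C_0$ is large. The boundary term in \eqref{rellich} is thus at most $C\lam^{2-\alpha}\Theta$.

We have $|y-x_n|\leq C|x|^{1+\alpha}$ and $|\nabla y-\be_n|\leq C|x|^\alpha$. Lemma \ref{lframe} therefore gives
$$
\partial_iX^k=\partial_i\partial_k\psi-b_i\zeta_s^k+O(\psi^{\alpha-1}),\qquad b_i=(\partial_i\theta_s+\theta_{s,i}\,\partial_s\theta_s)\cdot RV.
$$
Here $\partial_i\theta_s$ is taken at fixed $s$, and we have replaced $\partial_is=\theta_{0,i}$ by $\theta_{s,i}$ at the cost of an error $O(s^{2\alpha-1})=O(1)$. Note that $|b|\leq Cs^{\alpha-1}$, $|\nabla b|\leq Cs^{\alpha-2}$ and $|\zeta_s\cdot\nabla u|\leq C|w|+Cs^\alpha|\nabla u|$. With $q=\Delta\psi-b\cdot\zeta_s$ we get
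\begin{align*}
|DX[u]-\nabla^2\psi(\nabla u,\nabla u)|&\leq Cs^{\alpha-1}|w|\,|\nabla u|+C\psi^{\alpha-1}E,\\
|\dv X-q|&\leq C\psi^{\alpha-1},\\
|u\,a\nabla u\cdot\nabla q|&\leq C\lam^{-1}(\psi^{-2}+s^{\alpha-2})E.
\end{align*}
By Lemmas \ref{lrellich} and \ref{lerr}, \eqref{hyp} holds with $A=C\lam^2N$. Lemma \ref{labsorb} settles this case.

Now let $t=\dist(x,\partial M)>0$, and let $c$ be a small constant. If $r\geq ct$, then $B(x,r)$ lies in a ball of radius $Cr$ centered on the boundary. If $r<ct$, apply Proposition \ref{pdir} to the interior ball, rescaled to unit size. It bounds $r^{-1}\int_{B(x,r)}E$ by $Ct^{-1}\int_{B(x,t)}E+Ct\|f\|_2^2$, which is at most $C\lam^2N$ by the previous case.
\end{proof}

\section{The Neumann problem on surfaces}\label{secsurf}

\begin{proposition}\label{psurf}
If $n=2$ and $g$ is smooth, then $\Theta\leq C\lam^{2/3}(\log\lam)^{1/2}N$.
\end{proposition}

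Since $\alpha>2/3$, this gives $N\leq1+o(1)N$. So $N$ is bounded, and Theorem \ref{thmpos}(c) follows from Proposition \ref{pneu} and Lemma \ref{lmass}.

\begin{proof}
Divide $u$ by $\sqrt N$. Then $\Theta\leq\lam^\alpha$, and Lemma \ref{lerr} and Proposition \ref{pneu} hold with $N$ replaced by $1$. Let
$$
\bar E=|\nabla u|_g^2+\lam^2u^2,\qquad G=\lam^3+\|\nabla\bar E\|_{L^2(M)}.
$$
We shall prove
\begin{equation}\label{G}
G^2\leq C\lam^6\log\lam.
\end{equation}
This suffices. Indeed, averaging over a layer of width $h$ shows that the integral of $\bar E$ over any curve $\{y=\mathrm{const}\}$ in a boundary chart is at most $C(h^{-1}\lam^2+h^{1/2}G)$, and we take $h=\lam^{-2/3}$.

{\em Step 1: Conformal coordinates.}
Near a boundary point choose isothermal coordinates, $g=\rho_0|dx|^2$. Then flatten the boundary by a conformal map $\Phi$ defined on a half-disk. By the Kellogg--Warschawski theorem (\cite{Po}, Theorems 3.5 and 3.6), $\Phi'$ is $C^\alpha$ and nonzero up to the diameter. After a rotation and after shrinking the half-disk, $\re\Phi'\geq c$. From now on $(x_1,x_2)$ are the new coordinates and $y=x_2$, which is comparable to the old $y$. We have
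$$
\Delta u+\lam^2\rho u=f,\qquad\partial_2u|_{y=0}=0,\qquad\rho=|\Phi'|^2\rho_0\circ\Phi,
$$
with the Euclidean Laplacian, and $E=\rho\bar E$. By Cauchy's estimates, $|\nabla^j\rho|\leq Cy^{\alpha-j}$ for $j=1,2$. Note that $y^{\alpha-1}\in L^2$. All integrals below are over fixed smaller half-disks.

By Lemma \ref{lmass}, $\|f\|_\infty\leq C\lam^2$. The even extension of $u$ thus has bounded Laplacian and lies in $W^{2,p}$ for all $p<\infty$. In particular $G<\infty$. The Hessian $H=\nabla^2u$ satisfies $\|H\|_2\leq C\lam^2$. By \eqref{moser} and the interior gradient estimate,
$$
E(x)\leq C\lam^2\int_{B(x,2/\lam)}E+C\lam^2.
$$
We combine this with Proposition \ref{pneu} and with $\Theta\leq\lam^\alpha$, and obtain
\begin{equation}\label{Ebounds}
E\leq C\lam^3,\qquad\int_{B(x,r)}E\leq C\lam^2r\quad(r>0),\qquad\int_{y<1/\lam}y^{\alpha-1}E\leq C\lam^2.
\end{equation}
Since $\Phi'$ is $C^\alpha$ and $i\Phi'$ is normal at the boundary, $|\partial_2u|\leq C|w|+Cy^\alpha|\nabla u|$. So Lemma \ref{lerr} and \eqref{Ebounds} give
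\begin{equation}\label{u2}
\int y^{\alpha-1}|\partial_2u|\,|\nabla u|\leq C\lam^2.
\end{equation}

Most errors below are bounded by $\mathcal I=\int y^{\alpha-1}E^{3/2}(|H|+\lam E^{1/2})$. To estimate it, let $F$ be the even extension of $\chi\bar E$, and let $\mathsf M$ be the Hardy--Littlewood maximal operator. Comparing $F$ with its averages (Hedberg's argument) gives $F\leq C\lam^2/r+Cr\,\mathsf M|\nabla F|$ for all $r>0$. Hence $F^2\leq C\lam^2\,\mathsf M|\nabla F|$ and $\|F\|_4^2\leq C\lam^2G$. Therefore $\int F^3\,dx_1\leq3\|F\|_4^2\|\nabla F\|_2\leq C\lam^2G^2$ on every horizontal line, and
\begin{equation}\label{I}
\mathcal I\leq C\lam^2\Big(\int y^{2\alpha-2}E^3\Big)^{1/2}\leq C\lam^3G.
\end{equation}

{\em Step 2: Two currents.}
The stress tensor $T=2\nabla u\otimes\nabla u-\LL I$ satisfies
$$
\dv T=2f\nabla u+\lam^2u^2\nabla\rho,\qquad\operatorname{tr}T=2\lam^2\rho u^2,\qquad\det T=-E\LL.
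$$
Let $Z=i/\Phi'$, viewed as a vector field, so that $Z_2\geq c$. Let $\mu=\rho^{-1/2}$ and $q(x)=(\partial_1\mu)(x+\be_2/\lam)$. Define
$$
J=\chi(\mu T\be_1-qu\nabla u),\qquad K=\chi TZ.
$$
Both fields are continuous and $O(E)$, and $J_2=0$ at $y=0$. We claim that
\begin{equation}\label{divs}
\|\dv J\|_1+\|\dv K\|_1\leq C\lam^2.
\end{equation}
Since $Z$ is holomorphic, $\dv(TZ)=2fZ\cdot\nabla u+\lam^2u^2\dv(\rho Z)$. Here $\dv(\rho Z)$ is bounded, because $|\Phi'|^2Z=i\overline{\Phi'}$ is divergence free. This proves the claim for $K$. For $J$ one computes
\begin{multline*}
\dv(\mu T\be_1-qu\nabla u)=(\partial_1\mu-q)\LL-u\nabla u\cdot\nabla q\\
+2\partial_2u\,(\partial_2\mu\,\partial_1u-\partial_1\mu\,\partial_2u)+f(2\mu\,\partial_1u-qu).
\end{multline*}
The first two terms are $O(\lam^{-1}y^{\alpha-2}E)$ for $y\geq1/\lam$ and $O(y^{\alpha-1}E)$ for $y\leq1/\lam$. Lemma \ref{lerr} and \eqref{Ebounds} bound their integrals. The third term is covered by \eqref{u2}, and the last is $O(|f|E^{1/2})$. This proves \eqref{divs}.

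Extend $J_1$ evenly and $J_2$ oddly, and write $J=\nabla\phi_1+\nabla^\perp\phi_2$, where $\phi_1,\phi_2$ are the logarithmic potentials of $\dv J$ and $\operatorname{curl}J$. Then $\phi_2$ vanishes at $y=0$, and
$$
|\nabla\phi_1|\leq C|x|^{-1}*|\dv J|,\qquad|\phi_2|\leq C|x|^{-1}*|J|.
$$
By \eqref{Ebounds}, both $|x|^{-1}*|J|$ and $|x|^{-1}*|K|$ are at most $C\lam^2\log\lam$. In $\int_{y>0}J\wedge K$ we use Fubini's theorem for the part with $\phi_1$, and integrate by parts in the part with $\phi_2$. By \eqref{divs}, the result is $O(\lam^4\log\lam)$. Put $\omega=\chi^2\mu Z_2/\rho$. Since $J\wedge K=\omega\rho\det T+O(\lam^{-1}y^{\alpha-1}E^2)$, we have shown
\begin{equation}\label{det}
\lam^2\Big|\int\omega\rho E\LL\Big|\leq C\lam^6\log\lam+C\mathcal I.
\end{equation}

{\em Step 3: The gradient of the energy density.}
Let $V=(\Delta u)\nabla u-H\nabla u$. This is the cofactor matrix of $H$ applied to $\nabla u$. For smooth functions $\dv V=2\det H$ and $V\cdot H\nabla u=|\nabla u|^2\det H$, so
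$$
\dv(|\nabla u|^2V)=4\,V\cdot H\nabla u.
$$
By approximation this holds for the even extension of $u$. Test it with the even extension of $\omega$. Since $|\nabla\omega|\leq Cy^{\alpha-1}$, we get $\int\omega V\cdot H\nabla u=O(\mathcal I)$, that is,
$$
\int\omega|V|^2=\int\omega\,\Delta u\,\nabla u\cdot V+O(\mathcal I).
$$
On the right substitute $\Delta u=f-\lam^2\rho u$ and
\begin{equation}\label{V}
V=-\tfrac12\nabla E+f\nabla u+\tfrac12\lam^2u^2\nabla\rho.
\end{equation}
Then integrate by parts, using $\dv(u\nabla u)=\LL+fu$ and the boundary condition. The terms containing $f$ are bounded by $C\int|f|E(|H|+\lam E^{1/2})\leq C\lam^6$. Those containing $\nabla\rho$ or $\nabla\omega$ are $O(\mathcal I)$. Thus
\begin{align*}
\int\omega|V|^2&=\frac{\lam^2}2\int\omega\rho\,u\nabla u\cdot\nabla E+O(\lam^6+\mathcal I)\\
&=-\frac{\lam^2}2\int\omega\rho E\LL+O(\lam^6+\mathcal I).
\end{align*}
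By \eqref{V} and \eqref{Ebounds}, $\|V+\frac12\rho\nabla\bar E\|_2\leq C\lam^3$. With \eqref{I} and \eqref{det} we conclude that
$$
\int\chi^2|\nabla\bar E|^2\leq C\lam^6\log\lam+C\lam^3G.
$$
The same argument applies in an interior isothermal chart, with $\Phi=\mathrm{id}$, $q=0$, no reflection, and $1$ in place of $y^{\alpha-1}$. Summing over charts and absorbing $G$ gives \eqref{G}.
\end{proof}

\section{Counterexamples for the Neumann problem}\label{secex}

In this section the metric is Euclidean, and apart from $d_\lam$ the notation is new. Both domains are obtained from a smooth bounded domain whose boundary contains a piece of $\{x_n=0\}$. We insert there a sequence of small, disjoint graphs converging to a point.

\subsection{Large eigenfunctions on a $C^1$ domain}

\begin{lemma}\label{lripple}
Fix $J\geq1$. For small $\eps$ and $k=\sqrt{1-\eps^2}$ there are $\gamma\in C_0^\infty(\{|x'|<\eps^{-4}\})$ and a real function $v$ on $\{x_n>\gamma\}$, supported in $|x|\leq2\eps^{-4}$, such that
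$$
\|\gamma\|_{C^2}\leq\eps^{1/2},\qquad|v|\leq C,\qquad\|v\|_{L^2(B_1)}\geq c,\qquad d_k(v)\leq\eps^J.
$$
\end{lemma}

\begin{proof}
Let $X=\eps^3x'$ and $A=e^{-|X|^2}$. For odd $m\geq1$ and a polynomial $p(X)$ put
$$
H_m[p]=\frac{e^{imx_1}}{(2\pi)^{n-1}}\int e^{iX\cdot\xi-x_n\Lambda_m}\,\widehat{pA}(\xi)\,\chi(\eps^{1/2}\xi)\,d\xi,
$$
where $\Lambda_m=(|m\be_1+\eps^3\xi|^2-k^2)^{1/2}$. These functions are annihilated by $\Delta+k^2$. We have
$$
\Lambda_1=\eps(1+2\eps\xi_1+\eps^4|\xi|^2)^{1/2},
$$
and on the support of the integrand $\Lambda_m\geq\eps/2$, while all $\xi$-derivatives of $\Lambda_m$ are $O(\eps^2)$. Hence $H_m[p]$ and its derivatives are $O(\eps^\infty)$ where $x_n\geq-1$ and $|x|\geq\eps^{-4}$: use the exponential factor if $x_n\geq\eps^{-2}$, and integrate by parts otherwise. For $|x_n|\leq1$, Taylor's formula gives a uniform asymptotic expansion of $H_m[p]$ in powers of $\eps$, which may be differentiated. Each coefficient is $Ae^{imx_1-x_n\sqrt{m^2-1}}$ times a polynomial in $(X,x_n)$, the leading polynomial being $p$.

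We look for polynomials $F_j$ and $p_{m,j}$, finitely many for each $j$, such that
$$
v=\re\Big(H_1[1]+\sum_{j\geq1}\eps^j\sum_{m\geq3}H_m[p_{m,j}]\Big),\qquad\gamma=\re\Big(e^{2ix_1}\sum_{j\geq1}\eps^jF_j(X)\Big)
$$
satisfy $\partial_nv-\nabla\gamma\cdot\nabla'v=0$ at $x_n=\gamma$, as a formal series in $\eps$. The coefficient of $\eps^0$ vanishes, because the leading term of $v$ is $A\cos x_1$. Since $\gamma$ contains only even harmonics in $x_1$, the coefficient of $\eps^j$ is
$$
A\re\Big(F_j(e^{3ix_1}-e^{ix_1})-\sum_{m\geq3}\sqrt{m^2-1}\,p_{m,j}e^{imx_1}+\sum_{m\geq1}r_{m,j}e^{imx_1}\Big).
$$
Here $m$ is odd, and the finitely many polynomials $r_{m,j}(X)$ are determined by the earlier steps. Choose $F_j=r_{1,j}$, and then choose the $p_{m,j}$ to cancel the rest.

Stop at $j=J+2n+1$. Cut off $\gamma$ in $\log(1/\eps)\leq|X|\leq2\log(1/\eps)$, and cut off $v$ in $\eps^{-4}\leq|x|\leq2\eps^{-4}$. Both cutoffs produce errors $O(\eps^\infty)$, the first because of the Gaussian factor in the expansions. On the support of $\gamma$ all the polynomials are bounded by powers of $\log(1/\eps)$. The assertions follow, the last one from \eqref{defect}.
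\end{proof}

\begin{proof}[Proof of Theorem \ref{thmneg}(c)]
We construct smooth domains $M_i$, $i\geq5$, inductively, starting with the given domain $M_4$. By Weyl's law there are arbitrarily large $\lam$ such that $M_{i-1}$ has no $\lam_j^2$ within $3\tau$ of $\lam^2$, where $\tau=\lam^{-n}$. Put $\eps=\lam^{-1/i}$ and $R=4\eps^{-4}/\lam$. We obtain $M_i$ by inserting the graph of Lemma \ref{lripple}, scaled by $k/\lam$, at a new point of the flat boundary. The balls below are centered at that point. If $J$ is large in terms of $i$, the scaled and normalized function $v$ satisfies
\begin{equation}\label{vprop}
\|v\|_2=1,\qquad\|v\|_{L^2(B_{1/\lam})}\geq c\eps^{2n},\qquad d_\lam(v)\leq C\lam^{-3n}.
\end{equation}

Let $\mathcal V$ be the span of the eigenfunctions of $M_i$ with $|\lam_j^2-\lam^2|\leq\tau$. We claim that $\dim\mathcal V\leq C\eps^{-4n}$. Cover $M_i\cap B_{4R}$ by $O((\lam R/\delta)^n)$ cells, the images of grid cubes of side $\delta/\lam$ under the vertical shear which maps the half-space onto the region above the graph. Here $\delta$ is a small constant. If $\dim\mathcal V$ exceeds the number of cells, some $\phi\in\mathcal V$ of norm $1$ has mean zero on each cell. Let $W(t)=\int_{B_t}|\nabla\phi|^2$. For $t\leq4R$, the Poincar\'e and Caccioppoli inequalities give
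$$
\lam^2\int_{B_t}\phi^2\leq C\delta^2W(t+1/\lam),\qquad W(t)\leq C\lam^2\int_{B_{t+1/\lam}}\phi^2+C\tau^2/\lam^2.
$$
So $W(t)\leq\frac12W(t+2/\lam)+C\tau^2/\lam^2$ for $t\leq4R-1/\lam$. Since $\lam R$ is a positive power of $\lam$, iteration gives $W(3R)\leq C\tau^2/\lam^2$. Multiply $\phi$ by a radial cutoff which is $0$ on $B_R$ and $1$ outside $B_{2R}$. The result $\tilde\phi$ satisfies the Neumann condition on $M_{i-1}$, has norm $1-o(1)$, and $\|(\Delta+\lam^2)\tilde\phi\|_2\leq\tau+C\tau/\lam R$. This contradicts the choice of $\lam$ and proves the claim.

By the min-max principle, the number of eigenvalues in a compact interval does not increase under a deformation of the domain which is sufficiently small in $C^1$. So if each $\lam$ is chosen large enough, the claim and \eqref{vprop} remain true on the limit domain for every $i$. The limit domain is $C^1$, since the inserted slopes tend to zero.

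On this domain, the component of $v$ orthogonal to $\mathcal V$ has norm at most $3\lam\,d_\lam(v)/\tau=o(\eps^{2n})$. By \eqref{vprop} and Cauchy--Schwarz, one of the $u_j\in\mathcal V$ has $\|u_j\|_{L^2(B_{1/\lam})}\geq c\eps^{4n}$. For large $\lam$ this gives $\|u_j\|_\infty\geq\lam_j^{n/2-5n/i}$.
\end{proof}

\subsection{Trapping and focusing below $C^{1,2/3}$}

\begin{proposition}\label{ptrap}
Let $\alpha<2/3$. There is $\delta>0$ with the following property. For large $k$ and $\eps=k^{-\delta}$ there are a function $\gamma$ and a real $v\in H^1(\{x_n>\gamma\})$, supported in balls independent of $k$, such that
$$
\|\gamma\|_{C^{1,\alpha}}\leq C\eps,\quad\|v\|_2\leq C,\quad d_k(v)\leq C\eps^{3/2},\quad k\|v\|_{L^2(B_{1/k})}^2\geq c\eps^{41/28}.
$$
\end{proposition}

This implies Theorem \ref{thmneg}(b). Shrink the picture by the factor $L=\eps^{3/2}$ and put $\lam=k/L$. The $C^{1,\alpha}$ norm of the graph is then at most $C\eps L^{-\alpha}\leq C$. The left side of \eqref{conv} is at least $cL^{n-1}\eps^{41/28}=cL^n\eps^{-1/28}$, and the right side is at most $CL^n$. Inserting such graphs for a sequence $k\to\infty$ gives a $C^{1,\alpha}$ domain on which \eqref{conv}, and hence \eqref{main}, fails.

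\begin{proof}
We write $S\lessapprox S'$ if $S\leq C\eps^{-C_0}S'$, where $C$ may depend on $\delta$ but $C_0$ does not. An error is {\em negligible} if its contribution to the defect is $\lessapprox k^{-1/12}$. For small $\delta$ this is $O(\eps^{3/2})$. By \eqref{defect}, interior errors with $L^2$ norm $\lessapprox k^{2/3}$ and boundary errors with $L^2$ norm $\lessapprox k^{5/12}$ are negligible.

Everything will depend only on $r=|x'|$ and $x_n$. Away from the origin we take $v=r^{-(n-2)/2}U$, where $U$ is an approximate solution in the $(r,x_n)$-plane. It will satisfy $\|U\|_2\leq C$, and its boundary values will have $L^2$ norm $\lessapprox k^{1/3}$. The factor $r^{-(n-2)/2}$ adds only terms $O(|U|)$ to the equation and to the boundary condition, and these are negligible. So we work in the plane until Step 5.

{\em Step 1: The wall.} Put
$$
h=(2\eps k^2)^{-1/3},\qquad\theta_*=1/kh,\qquad K=\eps^{-3/7}.
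$$
Up to powers of $\eps$, $h$ is $k^{-2/3}$ and $\theta_*$ is $k^{-1/3}$. Define
$$
t_0=t_1=\eps^{1/28},\qquad t_{j+1}=\max(t_j^{3/2},K\theta_*/\eps)\quad(j\geq1).
$$
Let $m$ be the first index with $t_m=K\theta_*/\eps$. It is bounded in terms of $\delta$. Put $\theta_j=\eps t_j$ and $\rho_j=t_{j+1}/t_j\leq1$.

Take the circle of radius $1/\eps$ which touches the $r$-axis from above at $P_0=0$, and let $P_j$ be its point at arclength $j$. The wall is the following curve. It equals the axis for $r\leq1/4$, and the circle from $r=1/2$ to arclength $m+1/4$. It coincides with the second half of the chord $P_mP_{m+1}$. The two transitions are convex combinations made with fixed cutoffs. From $P_{m+1}$ it continues tangentially along an arc of length $1$ and curvature $\eps$, bending upward, and then it returns to the axis. It is a graph with $C^{1,1}$ norm $O(\eps)$. We shall modify it in Steps 2 and 4.

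{\em Step 2: The ripples.}
Near $P_{m+1}$ use arclength $s$ along the wall, with $s=0$ at $P_{m+1}$, and the distance $z$ from the wall. For $0<s<1$,
$$
\Delta=\partial_z^2-\eps(1-\eps z)^{-1}\partial_z+(1-\eps z)^{-2}\partial_s^2.
$$
Let $-\zeta$ be the first zero of the derivative of the Airy function, and $A(Z)=\operatorname{Ai}(Z-\zeta)$. Then $A(0)>0$, $A'(0)=0$ and
$$
A''+(\zeta-Z)A=0,\qquad A'''+(\zeta-Z)A'=A.
$$
Let $p=(k^2-\zeta h^{-2})^{1/2}$ and $\eta(s)=k^{-\Psi(s)}$, where $\Psi$ is a fixed smooth nondecreasing function, $0$ for $s\leq1/4$ and $2$ for $s\geq3/4$. Set
$$
W=h^{-1/2}e^{ips}\big(\eta\,A(z/h)-2iph^2\eta'A'(z/h)\big).
$$
The operator $\partial_z^2+h^{-2}(\zeta-z/h)+2ip\partial_s$ maps the bracket to $4p^2h^2\eta''A'$. The remaining terms of $\Delta+k^2$ are of relative size $\lessapprox k^2h^2+h^{-1}$. Hence $\|(\Delta+k^2)W\|_2\lessapprox k^{2/3}$. We cut off $W$ near $s=1$ and near $z=1$, at negligible cost.

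Let $\vartheta$ be a constant to be fixed in Step 5, $t=ps+\vartheta$ and $A_0=h^{-1/2}A(0)$. At $z=0$,
$$
\partial_z\re(e^{i\vartheta}W)=-2ph\zeta\eta'A_0\sin t.
$$
To cancel this, replace the arc by the curve
$$
z=\varphi(s)=\frac{\kappa(s)}{2p}\sin2t,\qquad\kappa=-4h\zeta\eta'/\eta=4h\zeta\Psi'\log k,
$$
and for $s>0$ put
$$
U=\re(e^{i\vartheta}W)+U_3,\qquad U_3=\frac{\kappa\eta A_0}{2\sqrt8}\,e^{-\sqrt8pz}\sin3t,
$$
again cut off near $z=1$. We have $|\varphi'|\lessapprox k^{-2/3}$ and $|\varphi''|\lessapprox k^{1/3}$. So $\|\varphi\|_{C^{1,\alpha}}\lessapprox k^{\alpha-2/3}$, which is $O(\eps)$ if $\delta$ is small. This is where $\alpha<2/3$ is needed.

The normal derivative on the new curve is a bounded multiple of $\partial_zU-(1-\eps z)^{-2}\varphi'\partial_sU$. By Taylor expansion at $z=0$, this equals
$$
-2ph\zeta\eta'A_0\sin t-\tfrac12\kappa p\eta A_0\sin3t+\kappa p\eta A_0\cos2t\sin t
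$$
up to terms $\lessapprox h^{-1/2}\lessapprox k^{1/3}$. The displayed sum vanishes, because $2\cos2t\sin t=\sin3t-\sin t$. Finally, $U_3$ has size $\lessapprox k^{-5/6}$ in $L^2$, and $\Delta+k^2$ costs a factor $\lessapprox k^{4/3}$ on it, since $8p^2-9p^2+k^2=\zeta h^{-2}$. So all errors in $s>0$ are negligible.

In the rest of the plane, $U$ will be the real part of $e^{i\vartheta}$ times a continuation of $W$, which we now construct.

{\em Step 3: The straight piece.}
Write $A(|Z|)=\int\beta(\xi)e^{i\xi Z}d\xi$. The function $\beta$ is real and even, and $\int\beta=A(0)>0$. Since $A'(0)=0$, all derivatives of $\beta$, including $\beta$ itself, are $O((1+|\xi|)^{-4})$. With an even cutoff $\chi$, let
$$
\beta_1=\chi(\xi/k^{1/6})\beta,\qquad\beta_2=\chi(\xi/K)\big(1-\chi(\xi/\eps^3)\big)\beta.
$$
Then $\|\beta-\beta_1\|_2\leq Ck^{-7/12}$ and $\|\beta_1-\beta_2\|_2\leq C\eps^{3/2}$. For $s\leq0$ the coordinates $(s,z)$ are Cartesian, and
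$$
W[\beta_i]=h^{-1/2}\int\beta_i(\xi)\exp\big(i\xi z/h+is\sqrt{k^2-\xi^2/h^2}\big)\,d\xi
$$
solves the equation and the Neumann condition at $z=0$ exactly. By non-stationary phase it may be cut off near $z=1$.

Continue $W$ to $s<0$ by $W[\beta_1]$. At $s=0$ the values differ by $O(k^{-7/12})$ in $L^2(dz)$, and their $z$-derivatives by $\lessapprox k^{1/4}$. We restore continuity by adding, in $s<0$, this difference times $\chi(ks)$. The added function has $\|\cdot\|_{1,k}\lessapprox k^{-1/12}$. The jump between $\partial_sW$ and $\partial_sW[\beta_1]$ has norm $\lessapprox k\cdot k^{-7/12}+k^{-1}h^{-2}\lessapprox k^{5/12}$. Both errors are negligible.

By a {\em beam} with focus $F$ we mean a function $R^{-1/2}b(\omega)e^{ikS}$. Here $R=|x-F|$, $S=\pm R+\mathrm{const}$, $\omega$ is the direction of $\nabla S$, and $b$ is real. The operator $\Delta+k^2$ maps it to $R^{-5/2}(b''+b/4)e^{ikS}$.

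Substitute $\xi=\sin\omega/\theta_*$ in $W[\beta_2]$ and apply stationary phase, with large parameter $k\theta_*^2$. In $-1/4\leq s\leq-1/8$, $z>0$, this shows that $W[\beta_2]$ is close to a beam $W_m$ converging to $F_m=P_{m+1}$, with
$$
b_m(\omega)=(2\pi/\theta_*)^{1/2}\cos\omega\ \beta_2(\sin\omega/\theta_*)\quad\text{for }\omega<0,\qquad b_m(\omega)=0\quad\text{for }\omega\geq0.
$$
Here $\omega$ is measured from the chord. The difference, and $k^{-1}$ times its gradient, have $L^2$ norm $\lessapprox(k\theta_*^2)^{-1}\lessapprox k^{-1/3}$. In this strip we pass from $W[\beta_1]$ to $W_m$ by a fixed partition of unity in $s$. This contributes $O(\eps^{3/2})$ to the defect, and it is the only error that is not negligible. The beam $W_m$ is supported strictly above the chord, in $|\omega|\leq C\theta_m$, and
$$
\|b_m\|_2\leq C,\qquad\int b_m\approx\|b_m\|_1\approx\theta_*^{1/2}.
$$

{\em Step 4: The mirrors.}
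We construct beams $W_j$ along the chords $P_jP_{j+1}$, for $j=m-1,\ldots,0$, with $\omega_j$ measured from the chord. The beam $W_0$ diverges from $F_0=0$. For $1\leq j<m$, $W_j$ converges to the point $F_j$ which lies on the extended chord at distance $\rho_j$ beyond $P_{j+1}$. Choose the constants in the phases so that $S_j=S_{j+1}$ at $P_{j+1}$.

The conic $\{S_j=S_{j+1}\}$ is tangent to the circle at $P_{j+1}$, and on it $\partial_\nu S_j=-\partial_\nu S_{j+1}$. Let $\sigma$ be its arclength from $P_{j+1}$, and let $\phi$ be the angle it makes with either ray. Then $2\phi=\eps+\omega_{j+1}-\omega_j$, and for $i=j,j+1$
\begin{equation}\label{ode}
\frac{dR_i}{d\sigma}=\pm\cos\phi,\qquad\frac{d\omega_i}{d\sigma}=\pm\frac{\sin\phi}{R_i}.
\end{equation}
At $\sigma=0$ we have $R_j\approx\rho_j$ and $R_{j+1}\approx1$. Let $C_1$ be a large constant. By \eqref{ode}, for $|\sigma|\leq2C_1t_{j+1}$ the quantities $R_j$, $R_{j+1}$ and $\phi$ change only by factors $1+O(t_0)$. The curvature of the conic there is at most $C\eps/\rho_j$.

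Replace the circle by the conic for $|\sigma|\leq C_1t_{j+1}$, and interpolate with a cutoff up to $|\sigma|=2C_1t_{j+1}$. The modification has $C^{1,2/3}$ norm at most
$$
C(\eps/\rho_j)\,t_{j+1}^{1/3}=C\eps\,t_jt_{j+1}^{-2/3}\leq C\eps.
$$

Define $b_j$ by requiring $R_j^{-1/2}b_j=R_{j+1}^{-1/2}b_{j+1}$ on this mirror. By \eqref{ode}, the map $\omega_j/\theta_j\mapsto\omega_{j+1}/\theta_{j+1}$ and its inverse have bounded derivatives of all orders, and $|d\omega_{j+1}/d\omega_j|=R_j/R_{j+1}$ is constant up to a factor $1+O(t_0)$. By induction, $b_j$ is supported in $|\omega_j|\leq C\theta_j$, with $C$ independent of $C_1$ for large $k$. Also, for each fixed $l$,
\begin{equation}\label{bj}
\|b_j\|_2\leq C,\qquad|b_j^{(l)}|\lessapprox\theta_j^{-l-1/2},\qquad\int b_j\approx\|b_j\|_1\approx(\theta_j/K)^{1/2}.
\end{equation}

The beams meet the wall only on the mirrors. Indeed, at small distance $d$ from $P_i$, $1\leq i\leq m$, the wall is at least $c\eps d$ away from the lines of both adjacent chords. The two beams there have width at most $C\eps(t_i+t_0d)$, which is smaller once $d\geq C_1t_i$. Elsewhere the wall is at least $c\eps$ below the chords, except along the last chord, where it does not rise above it, and near the origin, which is treated in Step 5.

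Take each beam on the part of its sector between the mirrors, and add them. The terms of order $k$ in the normal derivative cancel on each mirror. On the supports of the beams we have $R_j\theta_j\geq c\theta_m\geq c\theta_*$. By \eqref{bj}, the boundary errors are therefore $\lessapprox\theta_*^{-1}\lessapprox k^{1/3}$ in $L^2$, and the interior errors are $\lessapprox\theta_*^{-2}\lessapprox k^{2/3}$. Both are negligible. Each beam has bounded $L^2$ norm.

{\em Step 5: The focus.}
Choose $\vartheta$ so that the phase of $e^{i\vartheta}W_0$ is $k|x|-(n-1)\pi/4$. For $1/8\leq|x|\leq1/4$, $x_n>0$, the function constructed so far is then
\begin{equation}\label{far}
|x|^{-(n-1)/2}B(x/|x|)\cos\big(k|x|-(n-1)\pi/4\big),\qquad B=(r/|x|)^{-(n-2)/2}b_0.
\end{equation}
Extend $B$ to the unit sphere evenly in $x_n$, and put
$$
H(x)=\frac12\Big(\frac k{2\pi}\Big)^{(n-1)/2}\int_{S^{n-1}}B(\xi)\cos(kx\cdot\xi)\,d\xi.
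$$
This solves the equation and the Neumann condition on $x_n=0$ exactly. By the dual form of the trace theorem on the sphere (\cite{Ho1}, Theorem 7.1.26), $\|H\|_{L^2(B_1)}\leq C\|B\|_2\leq C$. By stationary phase, $H$ differs from \eqref{far} in the annulus by a function which is $\lessapprox k^{-1}$ and has gradient $\lessapprox1$. Joining the two with a radial partition of unity causes a negligible error and completes the construction of $v$.

By \eqref{bj}, $H(0)\approx k^{(n-1)/2}(\theta_0/K)^{1/2}$ and $|\nabla H|\leq CkH(0)$. Hence
$$
k\|v\|_{L^2(B_{1/k})}^2\geq c\,\theta_0/K=c\,\eps^{1+1/28+3/7}=c\,\eps^{41/28}.
$$
\end{proof}

\end{document}
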